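\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand{\vv}[1]{{\mathbf{#1}}}
\DeclareMathOperator{\ent}{ent}

\begin{document}

\title[The limits of interference alignment]{Diophantine approximation and the limits of interference alignment at finite power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Khintchine--Groshev theory for manifolds shows that every user of a generic wireless network can have half of its interference--free rate as the power $P$ tends to infinity. We prove that in large networks this limit is approached doubly exponentially slowly, whatever codes are used. With $K$ mutually interfering users, coming within one degree of freedom of $K/2$ requires $P\ge\exp\exp(cK)$. For $\varepsilon\le K^{-3}$, a loss of $\varepsilon$ per user is reached when $\log\log P\asymp K^2\log(1/\varepsilon)$. In a large hexagonal network the loss per user lies between two negative powers of $\log\log P$. We also determine all fully connected channels whose sum capacity stays within a constant of $\frac K4\log P$. The main tool is an inequality, with an absolute constant, showing that the entropy of a sum of dilates behaves like a Weil height.
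\end{abstract}

\maketitle

\noindent{\small {\it Mathematics Subject Classification}\/: Primary 11J83, 94A24; Secondary 11B30, 11K60, 94A17}

\smallskip

\noindent{\small{\it Keywords and phrases}\/: Metric Diophantine approximation, interference alignment, sums of dilates, Pl\"unnecke's inequality, entropy.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In real interference alignment, each transmitter of a wireless network sends an integer combination of monomials in the channel gains. The method succeeds if distinct combinations lie far enough apart. This is a question of Diophantine approximation on a manifold, and it is answered by the following special case of the theorems of Kleinbock and Margulis \cite{KM} and of Bernik, Kleinbock and Margulis \cite{BKM}.

\begin{theoremA}
Let $m_1,\dots,m_M$ be distinct non--constant monomials in $N$ variables and let $\varepsilon>0$. For almost every $\vv x\in\R^N$ there is a $\kappa>0$ such that
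\[
|a_0+a_1m_1(\vv x)+\dots+a_Mm_M(\vv x)|>\kappa\,\big(\max_{1\le i\le M}|a_i|\big)^{-M-\varepsilon}
\]
for all integers $a_0,\dots,a_M$ with $a_1,\dots,a_M$ not all zero.
\end{theoremA}

To state the consequence for communication we need some notation. A \emph{network} is a graph on a set of $K$ users, with non--zero real \emph{direct gains} $h_{ii}$ and non--zero real \emph{cross gains} $h_{ij}$, one for each ordered pair of neighbours $i\sim j$. The gains are constant in time and known to all. At each time step transmitter $j$ sends a real number $X_j$, and receiver $i$ observes
\[
Y_i=h_{ii}X_i+\sum_{j\sim i}h_{ij}X_j+Z_i ,
\]
where the $Z_i$ are independent standard Gaussians. Receiver $i$ wants the message of transmitter $i$. The messages are independent and every codeword has average power at most $P$. The \emph{sum capacity} $\cC(P)$ is the supremum of the total rates achievable with vanishing error probability by codes of any block length; see \cite{EK}. Using natural logarithms, define $L$ and the \emph{deficiency} $\eta$ by
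\[
L:=\tfrac12\log P\qquad\text{and}\qquad \cC(P)=\left(\tfrac12-\eta\right)KL .
\]
A user with no neighbours achieves the rate $L+O(1)$, and the ratio $\cC(P)/L$ counts the \emph{degrees of freedom} available at power $P$. Motahari, Oveis-Gharan, Maddah-Ali and Khandani \cite{MOMK} combined Theorem~A with the construction of Cadambe and Jafar \cite{CJ} to attain the upper bound of \cite{HN}.

\begin{theoremB}
For the complete graph on $K\ge2$ users and almost all gains, $\eta\to0$ as $P\to\infty$.
\end{theoremB}

Theorem~B gives no information at any particular power, and the need for quantitative statements is raised in \cite[\S4.7.1]{Jafar}. In response, Adiceam, Beresnevich, Levesley, Velani and Zorin \cite{ABLVZ} made the constant $\kappa$ explicit outside a set of prescribed measure, for every non--degenerate manifold. Two difficulties remain. The number of monomials must grow as $\eta$ decreases or $K$ increases, and the known constants deteriorate rapidly with it. More seriously, a bound for $\kappa$ concerns one coding scheme only, and leaves open the possibility that another scheme does far better. We are therefore led to the following.

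\medskip

\noindent\textbf{Problem.} \textit{How large must $P$ be for the deficiency of a network to be small, when arbitrary codes are allowed?}

\medskip

We shall see that for large networks the answer is doubly exponential. The reason is that Diophantine approximation, which makes alignment possible, also obstructs it.

\section{The capacity of networks at finite power}

\subsection{Large networks}

We say that the gains are \emph{random} if they are independent, satisfy $1\le|h_{ij}|\le2$, and have densities bounded by a constant $B\ge1$. Except in connection with Theorem~\ref{thm:fixed}, the positive constants $c$, $C$ and those implied by $\ll$, $\asymp$ and $O(\cdot)$ depend on $B$ only. In particular they do not depend on the number of users.

\begin{theorem}\label{thm:complete}
Consider the complete graph on $K\ge12$ users with random gains, and let $L\ge C$. With probability at least $1-C/L$,
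\[
\frac{c\,L^{-72/K^2}}{\log L}\ \le\ \eta\ \le\ C\,L^{-1/(10K^2)} .
\]
\end{theorem}

Thus $\eta\gg1/\log\log P$ for every large $P$ up to $\exp\exp(K^2)$. Solving the two inequalities for $L$ gives the following.

\begin{corollary}\label{cor:threshold}
On the event of Theorem~\ref{thm:complete}, for every $0<\varepsilon<1/2$,
\[
\log L\ge CK^2\log\frac1\varepsilon\quad\Longrightarrow\quad \eta\le\varepsilon\quad\Longrightarrow\quad \log L\ge cK^2\log\Big(1+\frac1{\varepsilon K^2}\Big).
\]
\end{corollary}

Taking $\varepsilon=1/K$, we see that no code provides $K/2-1$ degrees of freedom unless $P\ge\exp\exp(cK)$. For $\varepsilon\le K^{-3}$ the two conditions agree up to the constants, and the threshold is
\[
\log\log P\asymp K^2\log(1/\varepsilon).
\]

One might hope that this is an effect of each receiver hearing very many transmitters. It is not. The \emph{hexagonal network}, a standard model for cellular systems, has the $K=m^2$ users $(\Z/m\Z)^2$, two of them being neighbours if they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$.

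\begin{theorem}\label{thm:hex}
Let $L\ge C$ and consider a hexagonal network with $K\ge9\log L$ users and random gains. With probability at least $1-C/L$,
\[
\frac{c}{(\log L)^{3/2}}\ \le\ \eta\ \le\ C\left(\frac{\log\log L}{\log L}\right)^{1/2}.
\]
\end{theorem}

So half a degree of freedom per cell is approached uniformly in the size of the network, but the power needed to come within $\varepsilon$ of it is $\exp\exp(\varepsilon^{-\Theta(1)})$.

\begin{remark}
The results are not complete in every range. We do not determine the exponent in Theorem~\ref{thm:hex}. Nor do we prove that a \emph{fixed} deficiency $\varepsilon$ requires power doubly exponential in $K$ as $K\to\infty$. All constants are effective, but they are too large for numerical use.
\end{remark}

\subsection{A fixed network}

Our method also applies to individual gains. By a \emph{walk} we mean a sequence $w=(j_0,i_1,j_1,\dots,i_n,j_n)$ of users in which $j_{t-1}$ and $j_t$ are distinct neighbours of $i_t$. Its \emph{length} is $2n$ and its \emph{ratio} is
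\[
\mu(w):=\prod_{t=1}^n\frac{h_{i_tj_t}}{h_{i_tj_{t-1}}}.
\]
Let $\F\subset\R$ be the field generated by the ratios of closed walks. For three mutually neighbouring users $o,j,k$, put
\begin{equation}\label{theta}
\theta_o:=\frac{h_{oo}h_{kj}}{h_{oj}h_{ko}} .
\end{equation}
Both $\F$ and $\theta_o$ are unchanged when inputs and outputs are rescaled. A different choice of $j,k$ multiplies $\theta_o$ by an element of $\F$. Write $H(\beta)$ for the absolute Weil height of an algebraic number $\beta$.

\begin{theorem}\label{thm:fixed}
Fix arbitrary non--zero gains on the complete graph with $K\ge3$ users. The following are equivalent.
\begin{itemize}
\item[(a)] $\cC(P)=\frac K4\log P+O(1)$ as $P\to\infty$.
\item[(b)] $\F$ is a number field, and there is an $A>0$ such that $|\theta_o-\beta|\ge(2H(\beta))^{-A}$ for every user $o$ and every $\beta\in\F$.
\end{itemize}
\end{theorem}

For example, if the cross gains are rational, then (a) holds exactly when every direct gain is irrational and not a Liouville number.

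\subsection{Earlier work}

Etkin and Ordentlich \cite{EO} introduced sumset inequalities into converse proofs and showed that rational gains give fewer than $K/2$ degrees of freedom. This was developed in entropic form in \cite{WSV,SB,GSJBS}. These works concern a fixed network in the limit $P\to\infty$. At finite power, capacity has been approximated to within a constant, outside an exceptional set of gains, for the two--user X--channel \cite{NM} and for the symmetric interference channel \cite{OEN}; see also \cite{OE} for integer cross gains.

Closest in spirit to Theorem~\ref{thm:complete} is the work of Li and \"Ozg\"ur \cite{LO}. They treat \emph{linear} schemes over $n$ parallel channels and prove a loss per user of at least $cn^{-1/2}$, improving to $cn^{-1/4}$ when $n$ is less than exponential in $K^2$. The role of $n$ is played here by $L$, and our bound in the corresponding range is $c/\log L$. The use of ratios along closed walks is theirs in the linear setting.

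\section{Diophantine approximation as an obstruction}

This section is informal and is not used in the proofs. After rescaling, a three--user channel takes the form
\[
Y_1=\theta X_1+X_2+X_3+Z_1,\quad Y_2=X_1+h_{22}X_2+X_3+Z_2,\quad Y_3=X_1+\lambda X_2+h_{33}X_3+Z_3 .
\]
For the deficiency to be small, the two interfering signals must nearly coincide at each receiver. The first two receivers then force all users to employ nearly the same set of signals $A$, and the third forces $\lambda A$ to be nearly $A$. On the other hand, the first receiver can decode only if $\theta A$ is very different from $A$. These demands conflict. By the pigeonhole principle, $\theta$ cannot be distinguished at the noise level from a rational function of $\lambda$ with integer coefficients.

In a large network $A$ must be nearly invariant under many independent ratios $\lambda_1,\dots,\lambda_N$. There are $2^N$ multilinear monomials in these, so $N\approx\log L$ ratios suffice to approximate $\theta$ to within $e^{-L}$. Each ratio preserves $A$ up to a relative error of about $\eta$. Adding the errors over all $2^N\approx L$ monomials would give nothing. The key point, Theorem~\ref{thm:height} below, is that the whole polynomial has error only $O(N\eta)$. Hence $\eta\gg1/\log L$.

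\section{Preliminaries for Theorems~\ref{thm:complete}--\ref{thm:fixed}}

\subsection{Entropy of sums}

Fix a dimension $T$, which will be the block length of a code. Write $\ent$ for differential entropy and $I$ for mutual information. By a \emph{variable} we mean the law of a pair $\vv X=(X,W)$, where $X\in\R^T$ has finite second moment, the \emph{side information} $W$ takes values in a standard Borel space, and $\ent(X\,|\,W)$ is finite. Put
\[
\cH(\vv X):=\tfrac1T\ent(X\,|\,W)-\tfrac12\log(2\pi e).
\]
A random vector is regarded as a variable with trivial side information. Thus $\cH(A+Z)=I(A;A+Z)/T$ if $Z$ is a standard Gaussian vector independent of $A$.

Let $a\vv X:=(aX,W)$, so that $\cH(a\vv X)=\cH(\vv X)+\log|a|$ for $a\neq0$. \emph{Sums of variables are always formed from independent copies}, and carry the side information of all the summands. A summand with coefficient zero is ignored. Adding a summand cannot decrease $\cH$. Define
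\[
D(\vv U,\vv V):=\cH(\vv U+\vv V)-\cH(\vv V)\ge0\qquad\text{and}\qquad \ell_{\vv X}(a):=D(a\vv X,\vv X).
\]
Up to a sign, $D$ is the Ruzsa divergence of \cite{MK}. It equals $I(U;U+V)/T$, conditioned on the side information, and $D(a\vv U,a\vv V)=D(\vv U,\vv V)$ for $a\ne0$.

The inequalities of this subsection are standard; cf.\ \cite{KoM,MK}. Data processing gives
\begin{equation}\label{submod}
D(\vv U,\vv V+\vv V')\le D(\vv U,\vv V).
\end{equation}
Since $\cH(\vv U+\vv V')\le\cH(\vv U+\vv V+\vv V')$, this implies the triangle inequality
\begin{equation}\label{triangle}
D(\vv U,\vv V')\le D(\vv U,\vv V)+D(\vv V,\vv V').
\end{equation}
The sum of the observations $c_kU+V_k$ is less informative about $U$ than the list of them, and they are independent given $U$. Therefore
\begin{equation}\label{split}
D\Big(\big(\textstyle\sum_kc_k\big)\vv U,\ \sum_k\vv V_k\Big)\le\sum_kD(c_k\vv U,\vv V_k).
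\end{equation}

\begin{lemma}\label{lem:basic}
Let $\ell=\ell_{\vv X}$ and $a,b\in\R$. Then
\begin{itemize}
\item[(i)] $\ell(ab)\le\ell(a)+\ell(b)$, and $\ell(1/a)=\ell(a)-\log|a|$ if $a\ne0$;
\item[(ii)] $\ell(a+b)\le\ell(a)+\ell(b)+\ell(1)$, and $\ell(-1)\le2\ell(1)$;
\item[(iii)] $\ell(a)\ge\frac12\log(1+a^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{triangle} and scaling. The first claim of (ii) follows from \eqref{split} with $\vv U=\vv V_1=\vv V_2=\vv X$. For the second, take independent copies $X,X',X''$ and condition on their side information. Then
\[
I(X;X-X')\le I\big(X;(X+X'',X'+X'')\big)\le2\ent(X+X'')-2\ent(X).
\]
Part (iii) is the entropy power inequality $\ent(\sqrt t\,U+\sqrt{1-t}\,V)\ge t\ent(U)+(1-t)\ent(V)$, valid for independent $U,V$ and $0\le t\le1$ \cite{Lieb}, applied conditionally.
\end{proof}

\subsection{Auxiliary statements}

For a polynomial $F$, let $\|F\|$ be the sum of the absolute values of its coefficients.

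\begin{theorem}\label{thm:height}
There is an absolute constant $C$ with the following property. Let $\vv X$ be a variable in any dimension, let $\lambda_1,\dots,\lambda_N$ be non--zero reals, and let $F\in\Z[u_1,\dots,u_N]$ have degree at most $d_e$ in $u_e$. Then
\[
\ell_{\vv X}\big(F(\lambda_1,\dots,\lambda_N)\big)\le C\Big(\sum_{e=1}^Nd_e\,\ell_{\vv X}(\lambda_e)+\ell_{\vv X}(1)\log(2+\|F\|)\Big).
\]
\end{theorem}

This should be compared with the inequality $\log H(F(\lambda))\le\sum_ed_e\log H(\lambda_e)+\log\|F\|$ for algebraic numbers. The case of constant $F$ is an entropic form of a theorem of Bukh \cite{Bukh}; see also \cite{WSV}. Sums of transcendental dilates of finite sets are studied in \cite{CL}.

Next we need a substitute for Theorem~A in which the dependence on the dimension is explicit. Call a real random variable $x$ \emph{admissible} if $|x|\le4$ and its density is bounded by $4B$.

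\begin{theorem}\label{thm:KG}
Let $x_1,\dots,x_N$ be independent and admissible. Let $m_1,\dots,m_M$ be distinct monomials of degree at most $d$ in each of $N$ variables, where $d\ge1$. Let $q\ge2$ be an integer and let $0<\delta<1$.
\begin{itemize}
\item[(i)] With probability at least $1-\delta$, for every $r\le M$ and all integers $a_1,\dots,a_r$ in $(-q,q)$, not all zero,
\[
|a_1m_1(\vv x)+\dots+a_rm_r(\vv x)|\ge\big(\delta/C^N\big)^{2d}q^{-6dr}.
\]
\item[(ii)] Let $y_1,\dots,y_k$ be further independent admissible random variables, where $J:=2^k\ge7d$. Let
\[
F:=\sum_{S\subset\{1,\dots,k\}}\ \sum_{r=1}^Ma_{S,r}\,m_r(\vv x)\prod_{s\in S}y_s ,
\]
with coefficients $a_{S,r}$ chosen independently and uniformly from $\{0,\dots,q-1\}$. Let $F'$ be formed from the same $\vv x,\vv y$ with independent coefficients, and let $p(t)$ be the probability, given $\vv x,\vv y$, that $|F-F'|\le t$. Fix $0<t\le1$ and $0<\varepsilon\le1/2$. Then, with probability at least $1-2\delta$,
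\[
p(t)\le q^{-JM}+t^{1-\varepsilon}e^{\Lambda},\qquad\text{where}\quad\Lambda=C\Big(k\log\frac1\varepsilon+dN+d\log\frac q\delta\Big).
\]
\end{itemize}
\end{theorem}

In (i) the exponent of $q$ is worse than in Theorem~A, but the constant does not depend on the number of monomials. Part (ii) recovers the correct exponent for \emph{typical} pairs of points. Its proof is the averaging argument familiar from projection theorems \cite{Kaufman}. From Theorem~\ref{thm:KG} we shall deduce the following inhomogeneous statement.

\begin{proposition}\label{prop:approx}
Let $N\ge24$ and $L\ge C$, and put $\Omega:=CL^{12/N}\log L$. There are integers $d_1,\dots,d_N\ge0$, depending only on $N$, $L$ and $B$, with $\sum_ed_e\le\Omega$ and with the following property. Let $\lambda_1,\dots,\lambda_N$ be independent and admissible. With probability at least $1-2/L$, for every $\theta\in[-4,4]$ there are $F,G\in\Z[u_1,\dots,u_N]$, of degree at most $d_e$ in $u_e$, such that
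\[
\|F\|,\|G\|\le e^{\Omega},\qquad |G(\lambda)\theta-F(\lambda)|\le e^{-L},\qquad|G(\lambda)|\ge e^{-L/10}.
\]
\end{proposition}

Theorem~\ref{thm:KG} and Proposition~\ref{prop:approx} are proved in \S\ref{sec:KG}, and Theorem~\ref{thm:height} in \S\S\ref{sec:height}--\ref{sec:plun}.

\section{Proof of Theorems~\ref{thm:complete} and~\ref{thm:hex} modulo the auxiliary statements}

\subsection{From codes to dilates}\label{sec:codes}

Both of our graphs are regular of degree at least two. By Fano's inequality there are a block length $T$ and independent inputs $X_i\in\R^T$, with $\E\|X_i\|_2^2\le TP$, such that the numbers $r_i:=I(X_i;Y_i)/T$ satisfy $\sum_ir_i\ge\cC(P)-K$. Let $\vv X_i$ be the sum of $X_i$ and an independent standard Gaussian vector. For an edge $\{i,j\}$ define the \emph{slack}
\[
s_{ij}:=L+4-r_i-r_j .
\]
By regularity, the average slack $\bar s$ over all edges satisfies
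\begin{equation}\label{avg}
\bar s\le2\eta L+6 .
\end{equation}

\begin{lemma}\label{lem:code}
If $j$ and $k$ are distinct neighbours of $i$, then
\[
D(h_{ik}\vv X_k,h_{ij}\vv X_j)\le s_{ij}\qquad\text{and}\qquad D(h_{ii}\vv X_i,h_{ij}\vv X_j)\ge r_i-1 .
\]
In particular, every slack is non--negative.
\end{lemma}

\begin{proof}
If $A$ is independent of the standard Gaussian $Z$ and $\sigma\ge1$, then
\begin{equation}\label{noise}
\cH(A+Z)\le\cH(A+\sigma Z)\le\cH(A+Z)+\log\sigma .
\end{equation}
The second inequality says that $I(A;A+\sigma Z)\le I(A;A+Z)$. Also, as the inputs are independent, revealing interfering inputs to a receiver cannot decrease its information. Hence
\[
r_j\le\cH(h_{jj}X_j+Z)\le\cH(\vv X_j)+\log2\le\cH(h_{ij}\vv X_j)+\log2 .
\]
Similarly, with $A=h_{ij}X_j+h_{ik}X_k$,
\[
r_i\le\cH(h_{ii}X_i+A+Z)-\cH(A+Z)\le\tfrac12\log(1+12P)-\cH(h_{ij}\vv X_j+h_{ik}\vv X_k)+\tfrac12\log8 .
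\]
Adding these gives the first claim, since $\frac12\log(13\cdot8\cdot4)<4$. The second follows from
\[
r_i\le\cH(h_{ii}X_i+h_{ij}X_j+Z)-\cH(h_{ij}X_j+Z)\le D(h_{ii}\vv X_i,h_{ij}\vv X_j)+\log2 .\qedhere
\]
\end{proof}

For a walk $w$ from $j_0$ to $j_n$, let $s(w)$ be the sum of the slacks of its edges, counted with multiplicity. By Lemma~\ref{lem:code}, scaling and \eqref{triangle},
\begin{equation}\label{walk}
D(\mu(w)\vv X_{j_n},\vv X_{j_0})\le s(w).
\end{equation}

\begin{lemma}\label{lem:ell}
Let $o,j,k$ be mutual neighbours. Put $s_\triangle:=s_{oj}+s_{ok}+s_{jk}$ and $\ell:=\ell_{\vv X_o}$. Then
\begin{itemize}
\item[(i)] $\ell(\mu(w))\le s(w)$ for every closed walk $w$ starting at $o$, and $\ell(1)\le2s_\triangle$;
\item[(ii)] $\ell(a)\le1$ whenever $|a|\le e^{-L}$;
\item[(iii)] $\ell(\theta_o)\ge L/2-2s_\triangle$, where $\theta_o$ is given by \eqref{theta}.
\end{itemize}
\end{lemma}

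\begin{proof}
Part (i) is \eqref{walk}, since the walk $(o,j,k,j,o)$ has ratio $1$. For (ii), \eqref{submod} gives
\[
\ell(a)\le D(a\vv X_o,Z)\le\tfrac12\log\big(1+a^2(P+1)\big)\le1 .
\]
For (iii), note that $2r_o=L+4-s_{oj}-s_{ok}+s_{jk}\ge L+4-s_\triangle$. The walk $(j,k,o)$ has ratio $\mu=h_{ko}/h_{kj}$. By Lemma~\ref{lem:code}, \eqref{triangle} and \eqref{walk},
\[
r_o-1\le D(h_{oo}\vv X_o,h_{oj}\mu\vv X_o)+D(\mu\vv X_o,\vv X_j)\le\ell(\theta_o)+s_\triangle .\qedhere
\]
\end{proof}

\subsection{The lower bounds for $\eta$}

An \emph{$(N,\rho)$--frame} consists of three mutual neighbours $o,j,k$ and closed walks $w_1,\dots,w_N$ starting at $o$, each of length at most $\rho$. We require that $w_e$ follows some walk, goes round a cycle of length four, and retraces the first walk, and that the $N$ cycles involve disjoint sets of gains. The ratio $\lambda_e:=\mu(w_e)$ is then the ratio of the cycle. Hence $\lambda_1,\dots,\lambda_N$ are independent and admissible.

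Suppose that the graph has such a frame with $N\ge24$, and that its automorphism group is transitive on edges. Call a frame \emph{good} if its ratios satisfy the conclusion of Proposition~\ref{prop:approx}. By Markov's inequality, with probability at least $1-4/L$, at least half of the automorphisms send the given frame to a good one. Assume that this is so.

Consider a good frame and take $F,G$ corresponding to $\theta=\theta_o$, noting that $|\theta_o|\le4$. By Lemmas~\ref{lem:basic} and~\ref{lem:ell}(ii),
\[
\ell(\theta)\le\ell\big(G(\lambda)\theta\big)+\ell\big(1/G(\lambda)\big)\le\ell(F(\lambda))+1+\ell(1)+\ell(G(\lambda))+L/10 .
\]
We bound the right--hand side by Theorem~\ref{thm:height} and Lemma~\ref{lem:ell}(i), and the left--hand side by Lemma~\ref{lem:ell}(iii). This gives
\[
L\ll\sum_ed_e\,s(w_e)+\Omega\,s_\triangle .
\]
For a frame that is not good, the right--hand side is still non--negative. Now average over all automorphisms. By transitivity each slack is replaced by $\bar s$, so \eqref{avg} yields
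\begin{equation}\label{final}
L\ll\Omega\rho\,\bar s\le\Omega\rho\,(2\eta L+6).
\end{equation}
In both applications $\Omega\rho\ll L^{2/3}$, so \eqref{final} gives $\eta\gg1/(\Omega\rho)$ for large $L$.

\medskip

\noindent\emph{The complete graph.} Choose $\lfloor K/2\rfloor$ disjoint pairs of users. Each ordered choice of two different pairs $\{a,a'\}$, $\{b,b'\}$ gives the cycle $(a,b,a',b',a)$. It involves the gains from transmitters $a,a'$ to receivers $b,b'$, so different choices involve disjoint gains. Every user is reached from $o$ by a walk of length at most two. We obtain a frame with $\rho=8$ and
\[
N=\lfloor K/2\rfloor\big(\lfloor K/2\rfloor-1\big)\ge K^2/6\ge24 .
\]
Thus $\Omega\ll L^{72/K^2}\log L$, which proves the lower bound in Theorem~\ref{thm:complete}.

\medskip

\noindent\emph{The hexagonal network.} The translations and the rotation $(x,y)\mapsto(-y,x+y)$ generate a group that is transitive on edges. Let $n=\lceil\sqrt{\log L}\,\rceil$, so that $2n\le m$. Take $o=(0,0)$, $j=(1,0)$, $k=(0,1)$. For $v\in\{0,2,\dots,2n-2\}^2$ take the cycle
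\[
\big(v,\ v+(1,0),\ v+(1,1),\ v+(0,1),\ v\big),
\]
reached from $o$ by horizontal and vertical steps. These cycles are disjoint. We obtain a frame with $N=n^2\ge\log L$ and $\rho\ll n$. Thus $\Omega\rho\ll(\log L)^{3/2}$, which proves the lower bound in Theorem~\ref{thm:hex}.

\subsection{The upper bounds for $\eta$}\label{sec:upper}

For independent scalar inputs of power at most $P$, the rates $I(X_i;Y_i)$ are simultaneously achievable \cite{EK}. We estimate them as follows.

\begin{lemma}\label{lem:rate}
Suppose that the inputs are independent, scalar and finitely valued, and that the interference $\sum_{j\sim i}h_{ij}X_j$ takes at most $Q$ values. For one neighbour $j$, let $V,V'$ be independent copies of $h_{ii}X_i+h_{ij}X_j$. Then
\[
I(X_i;Y_i)\ge-\log\Prob(|V-V'|\le1)-\log Q-O(1).
\]
\end{lemma}

\begin{proof}
We have $I(X_i;Y_i)\ge\cH(Y_i)-\log Q$ and $\cH(Y_i)\ge\cH(V+Z)\ge I(\lfloor V\rfloor;V+Z)$. The Shannon entropy of $\lfloor V\rfloor$ is at least $-\log\Prob(\lfloor V\rfloor=\lfloor V'\rfloor)$. Given $V+Z$ it is $O(1)$, because the integer $\lfloor V+Z\rfloor-\lfloor V\rfloor$ has bounded second moment.
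\end{proof}

The construction in the next lemma is that of \cite{CJ,MOMK}, with monomials restricted by total degree as in \cite{OT}, and with the extra multipliers of Theorem~\ref{thm:KG}(ii).

\begin{lemma}\label{lem:ach}
Consider a network with random gains, with $N$ cross gains and no isolated user, and let $L\ge C$. There are input distributions, depending on the gains and on auxiliary random parameters, such that each user satisfies
\[
I(X_i;Y_i)\ge\big(\tfrac12-CL^{-1/(10N)}\big)L
\]
with probability at least $1-2L^{-2}$.
\end{lemma}

\begin{proof}
Put $n=\lfloor L^{1/(10N)}\rfloor$. We may assume that $n$ is large, since otherwise the claim is trivial. Then $N\le\log L$. Let $d=Nn$, and let $\cM$ be the set of monomials in the cross gains of total degree at most $d$. Its size $M=\binom{N+d}N$ satisfies
\[
n\le d\le M\le(e(n+1))^N\le L^{1/5}.
\]
The number of monomials of total degree at most $d+1$ is $M\frac{N+d+1}{d+1}\le(1+\frac1n)M$.

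Choose $J=2^k$ with $7(d+1)\le J<14(d+1)$, and put $q=\lfloor e^{L/(2JM)}\rfloor$. Note that $JM\ll L^{2/5}$ and $L/n\ge L^{9/10}$. The auxiliary parameters $y_1,\dots,y_k$ are independent and uniform on $[1,2]$. Each user $j$ independently forms a sum $F_j$ as in Theorem~\ref{thm:KG}(ii) from the monomials in $\cM$. Then $|F_j|\le e^b$, where $b:=\log(JMq\,2^{d+k})\ll L/n$. Let $X_j:=e^{L-b}F_j$, which meets the power constraint.

Up to the factor $e^{L-b}$, the interference at receiver $i$ is a combination of at most $(1+\frac1n)JM$ fixed monomials with integer coefficients in $[0,Nq)$. Hence
\[
\log Q\le\big(1+\tfrac1n\big)JM\log(Nq)\le L/2+O(L/n).
\]
On the other hand, $h_{ii}F_i+h_{ij}F_j$ is a sum as in Theorem~\ref{thm:KG}(ii), formed from the $2M$ distinct monomials of $h_{ii}\cM\cup h_{ij}\cM$. These involve $N+1$ variables and have degree at most $d+1$. Apply that theorem with $t=e^{b-L}$, $\varepsilon=1/n$ and $\delta=L^{-2}$. We have $q^{-2JM}\le e^{-L+2JM}$. Since $d\log q\le L/M$, we also have $\Lambda\ll L/n$. So $p(t)\le e^{-L+O(L/n)}$ with the stated probability, and Lemma~\ref{lem:rate} completes the proof.
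\end{proof}

By Markov's inequality, with probability at least $1-2/L$ the conclusion of Lemma~\ref{lem:ach} fails for a proportion at most $1/L$ of the users. The capacity does not depend on the auxiliary parameters. Taking $N=K(K-1)$ therefore proves the upper bound in Theorem~\ref{thm:complete}.

For the hexagonal network, let $u=\lfloor(\log L/(60\log\log L))^{1/2}\rfloor$, so that $u\le m$. Represent coordinates in $\{0,\dots,m-1\}$ and silence every user having a coordinate divisible by $u$. This affects a proportion at most $4/u$ of the users. The others fall into components with at most $6u^2$ cross gains each, and $L^{-1/(60u^2)}\le1/\log L$. An isolated user achieves the rate $L$. Apply Lemma~\ref{lem:ach} to every other component, and then apply Markov's inequality to all users together. We get $\eta\ll1/u+1/\log L$ with probability at least $1-2/L$. This completes the proof of Theorem~\ref{thm:hex}.

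\section{Proof of Theorem~\ref{thm:fixed} modulo Theorem~\ref{thm:height}}

In this section the constants may depend on the gains. The arguments of \S\ref{sec:codes} remain valid with the constants $4$ and $1$ in the definition of $s_{ij}$ and in Lemma~\ref{lem:code} replaced by larger ones. In particular $\bar s\ge0$ gives $\cC(P)\le KL/2+O(1)$.

\subsection{(a) implies (b)}

The ratios of closed walks lie in the finitely generated abelian group generated by the gains. So finitely many of them generate $\F$, and we may take the walks to start at any given user $o$. Under (a), the slacks are non--negative with bounded average, so they are bounded. By Lemma~\ref{lem:ell}, for each large $L$ there is a variable whose function $\ell$ satisfies
\begin{equation}\label{bounded}
\ell(1)\ll1,\qquad\ell(\lambda)\ll1,\qquad\ell(\theta_o)\ge L/2-O(1),\qquad\ell(a)\le1\ \text{ for }|a|\le e^{-L},
\end{equation}
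where $\lambda$ is any of the generators.

Suppose that some generator $\lambda$ is transcendental. For large $n$, the pigeonhole principle gives a non--zero $G\in\Z[u]$, of degree at most $n$ and with coefficients bounded by $2^n$, such that $\gamma:=G(\lambda)$ satisfies $|\gamma|=e^{-a}$ with $cn^2\le a<\infty$. By Theorem~\ref{thm:height}, $\ell(\gamma)\ll n$. Expanding $\theta_o$ greedily in powers of $\gamma$, we find integers $c_j$ with
\[
\Big|\theta_o-\sum_{0\le j\le\lceil L/a\rceil}c_j\gamma^j\Big|\le e^{-L},\qquad|c_j|\le|\theta_o|+e^a .
\]
A second application of Theorem~\ref{thm:height}, together with Lemma~\ref{lem:basic}(ii), gives
\[
\ell(\theta_o)\ll(L/a+1)\,n+a+\log L\ll L/n+a+\log L ,
\]
with implied constants independent of $n$. If we fix $n$ large and let $L\to\infty$, this contradicts \eqref{bounded}. Hence $\F$ is a number field.

Let $\omega_1,\dots,\omega_\nu$ be an integral basis of $\F$. Each $\omega_i$ is a fixed rational expression in the generators, so $\ell(\omega_i)\ll1$ by Lemma~\ref{lem:basic}. Every $\beta\in\F$ can be written as $\sum_ia_i\omega_i/b$ with integers $a_i,b$ of size at most $(2H(\beta))^{O(1)}$. By Theorem~\ref{thm:height} and Lemma~\ref{lem:basic}(i), $\ell(\beta)\ll\log(2H(\beta))$. If $|\theta_o-\beta|\le e^{-L}$ with $L$ large, then \eqref{bounded} and Lemma~\ref{lem:basic}(ii) give $L\ll\log(2H(\beta))$. This is (b).

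\subsection{(b) implies (a)}

The bipartite graph joining each transmitter to the other receivers is connected. Rescale the inputs and outputs so that the gains on a spanning tree equal $1$. The other cross gains then lie in $\F$, and after a further rescaling they are all algebraic integers of $\F$. Each $h_{oo}$ is now a multiple of $\theta_o$ by a non--zero element of $\F$, so it satisfies the inequality in (b) with a new $A$. Rescaling changes the power and noise levels by constant factors, which affects the rates below by $O(1)$.

Fix a large integer $J$ and put $q=\lceil e^{L/(2J\nu)}\rceil$. For $\xi\in[1,2]^J$ and a small constant $c>0$, let
\[
X_j:=\frac{c\,e^L}q\sum_{s=1}^J\xi_s\alpha_{j,s},
\]
where the $\alpha_{j,s}$ are independent and uniform on $\{\sum_ia_i\omega_i:a_i\in\Z,\ 0\le a_i<q\}$. The interference at each receiver takes $O(q^{J\nu})=O(e^{L/2})$ values.

In the notation of Lemma~\ref{lem:rate}, $V-V'=c\,e^Lq^{-1}\sum_s\xi_s\gamma_s$. Here the $\gamma_s=h_{ii}\beta_s+h_{ij}\beta'_s$ are independent, and $\beta_s,\beta'_s$ are differences of two independent $\alpha$'s. By (b) and Liouville's inequality, there is a constant $A'\ge0$, independent of $J$, such that $|\gamma_s|\ge q^{-A'}$ unless $\beta_s=\beta'_s=0$. Using the randomness of a single coefficient, we also have $\Prob(|\gamma_s|\le zq)\ll z$ for $z\ge1/q$.

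Let $\zeta:=\max_s|\gamma_s|/q$. Then $\Prob(\zeta=0)=q^{-2J\nu}\le e^{-L}$ and $\Prob(\zeta\le z)\ll z^J$ for $z\ge1/q$. Taking $J\ge A'+2$, we get
\[
\E[\zeta^{-1};\zeta>0]\ll1+q^{A'+1-J}\ll1 .
\]
For fixed $\gamma_s$ with $\zeta>0$, the set of $\xi$ with $|V-V'|\le1$ has measure $O(e^{-L}/\zeta)$. Hence the mean over $\xi$ of $\Prob(|V-V'|\le1)$ is $O(e^{-L})$, and some $\xi$ satisfies such a bound for all $K$ receivers at once. By Lemma~\ref{lem:rate}, every user achieves the rate $L/2-O(1)$. \qed

\section{Proof of Theorem~\ref{thm:KG} and Proposition~\ref{prop:approx}}\label{sec:KG}

\begin{lemma}\label{lem:small}
Let $x_1,\dots,x_N$ be independent and admissible. Let $F$ be a real polynomial of degree at most $d$ in each variable, with a coefficient of modulus at least $A>0$. For $0<\varepsilon\le1/2$,
\[
\E\,|F(\vv x)|^{-(1-\varepsilon)/d}\le(C/\varepsilon)^NA^{-(1-\varepsilon)/d}.
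\]
\end{lemma}

\begin{proof}
Let $N=1$ and $F(x)=a\prod_j(x-z_j)$. Then $A\le2^d|a|\prod_j\max(1,|z_j|)$, and so
\[
|F(x)|^{-(1-\varepsilon)/d}\le2A^{-(1-\varepsilon)/d}\prod_j\Big(\frac{\max(1,|z_j|)}{|x-z_j|}\Big)^{(1-\varepsilon)/d}.
\]
For every complex $z$ we have $\E\,(\max(1,|z|)/|x-z|)^{1-\varepsilon}\ll1/\varepsilon$. Indeed, the quotient is at most $2$ if $|z|\ge8$, and otherwise we use the bound on the density. There are at most $d$ factors, so H\"older's inequality gives the claim.

For $N>1$, regard $F$ as a polynomial in $x_N$. One of its coefficients is a polynomial $F_0$ in the other variables having a coefficient of modulus at least $A$. Apply the case $N=1$ with $|F_0(x_1,\dots,x_{N-1})|$ in place of $A$, and use induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KG}}

Let $\mathcal G_r$ be the set of non--zero integer combinations of $m_1,\dots,m_r$ with coefficients in $(-q,q)$. It has at most $(2q)^r$ elements. By Lemma~\ref{lem:small} with $\varepsilon=1/2$,
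\[
\E\sum_{r=1}^M(4q)^{-r}\sum_{G\in\mathcal G_r}|G(\vv x)|^{-1/(2d)}\le C^N .
\]
With probability at least $1-\delta$ the double sum is at most $A:=C^N/\delta$. Since $4q\le q^3$, we then have
\[
|G(\vv x)|\ge t_r:=A^{-2d}q^{-6dr}\qquad\text{for all }G\in\mathcal G_r .
\]
This proves (i). Fix such an $\vv x$ and write
\[
F-F'=\sum_SG_S(\vv x)\prod_{s\in S}y_s,\qquad\zeta:=\max_S|G_S(\vv x)| .
\]
The $J$ random polynomials $G_S$ are independent. We have $\zeta=0$ with probability $q^{-JM}$, and otherwise $\zeta\ge t_M$.

Condition on all coefficients except $a_{S,1},\dots,a_{S,r}$. The $q^r$ equally likely values of $G_S(\vv x)$ are then at distance at least $t_r$ from one another, so at most one has modulus less than $t_r/2$. Thus $\Prob(\zeta<t_r/2)\le q^{-Jr}$. As $J\ge7d$,
\[
\E[\zeta^{-1};\zeta>0]\le\sum_{r=0}^{M-1}\frac{2q^{-Jr}}{t_{r+1}}\le4A^{2d}q^{6d}.
\]
Now fix coefficients with $\zeta>0$. By Lemma~\ref{lem:small} with $d=1$, the probability over $\vv y$ that $|F-F'|\le t$ is at most
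\[
(C/\varepsilon)^k(t/\zeta)^{1-\varepsilon}\le(C/\varepsilon)^kt^{1-\varepsilon}(1+\zeta^{-1}).
\]
So the non--negative quantity $p(t)-q^{-JM}$ has mean at most $5(C/\varepsilon)^kA^{2d}q^{6d}t^{1-\varepsilon}$ over $\vv y$. Markov's inequality gives (ii). \qed

\subsection{Proof of Proposition~\ref{prop:approx}}

Put
\[
N_1:=\min\{\lceil\log_2L\rceil,\lfloor N/2\rfloor\},\qquad d:=\lceil L^{1/N_1}\rceil,\qquad k:=\lceil\log_2(7d)\rceil .
\]
Then $N_1\ge12$, $d\le2L^{1/12}$ and $d\le2L^{3/N}$. We use Theorem~\ref{thm:KG} with $\vv x=(\lambda_1,\dots,\lambda_{N_1})$, $q=2$, $\delta=1/L$, and all $M=(d+1)^{N_1}\ge L$ monomials of degree at most $d$ in each variable.

\medskip

\noindent\emph{Case 1: $k\le N/2$.} Take the next $k$ of the $\lambda_e$ as $\vv y$, and let $\varepsilon=1/L$ and $t=4e^{-L}$. Then $\Lambda\ll d\log L\ll\sqrt L$. So $p(t)\le e^{-L+O(\sqrt L)}$ with probability at least $1-2/L$.

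The values of the sum in Theorem~\ref{thm:KG}(ii) have modulus at most $JM4^{dN_1+k}=e^{O(\sqrt L)}$. Let $\mathcal P$ be a maximal $2e^{-L}$--separated set of these values. All the values are covered by $\#\mathcal P$ intervals of length $t$, so the Cauchy--Schwarz inequality gives $p(t)\ge1/\#\mathcal P$. Hence $\#\mathcal P\ge e^{L-O(\sqrt L)}$. Taking every $\lceil e^{9L/10}\rceil$-th element, we obtain an $e^{-L/10}$--separated subset $\mathcal Q$ with $\#\mathcal Q\ge e^{L/10-O(\sqrt L)}$.

The numbers $\theta v-u$ with $(u,v)\in\mathcal P\times\mathcal Q$ lie in an interval of length $e^{O(\sqrt L)}$. Therefore two different pairs satisfy
\[
|\theta(v-v')-(u-u')|\le e^{-L}.
\]
Here $v\ne v'$, because $\mathcal P$ is $2e^{-L}$--separated. Write $v-v'=G(\lambda)$ and $u-u'=F(\lambda)$. These polynomials have coefficients in $\{-1,0,1\}$, degree at most $d$ in each of the first $N_1$ variables, and degree at most one in each of the next $k$. Both $dN_1+k$ and $\log(JM)$ are $O(d\log L)$, as required.

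\medskip

\noindent\emph{Case 2: $k>N/2$.} Now $14d>2^{N/2}$. Hence $N\ll\log d$ and $\log L\le N_1\log d\ll d$. Assume the conclusion of Theorem~\ref{thm:KG}(i), and call $-\log|G(\vv x)|$ the \emph{depth} of a polynomial $G$.

Let $Cd^2\le r\le M$. The $2^r$ sums of subsets of $m_1(\vv x),\dots,m_r(\vv x)$ lie in an interval of length $2r\,4^{dN_1}$. By the pigeonhole principle some element of $\mathcal G_r$ has depth at least $r/2$. By Theorem~\ref{thm:KG}(i) its depth is at most $C_1dr$, for a constant $C_1\ge1$. Take $r=\lfloor\tau/(C_1d)\rfloor$. For a suitable constant $C_2$ and every $\tau\in[C_2d^3,2L]$, we obtain a polynomial of norm at most $L$ whose depth lies in $[\tau/(4C_1d),\tau]$.

Let $1\le j\le\lceil L\rceil$. Start from $\tau=j+C_2d^3$, choose such a polynomial, subtract its depth from $\tau$, and repeat until $\tau<C_2d^3$. This takes $O(d\log L)$ steps. The product $G_j$ of the chosen polynomials has depth in $[j,j+C_2d^3]$.

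Now put $\vartheta_0=\theta$ and $\vartheta_j=\vartheta_{j-1}-c_jG_j(\vv x)$, where $c_j$ is $\vartheta_{j-1}/G_j(\vv x)$ rounded towards zero. Then $|\vartheta_j|\le e^{-j}$ and $|c_j|\le4e^{1+C_2d^3}$. Hence $F:=\sum_jc_jG_j$ satisfies $|\theta-F(\vv x)|\le e^{-L}$. Its degree in each variable and $\log\|F\|$ are at most $O(d^3)$. Since $Nd^3\ll d^4\ll L^{12/N}$, we may take this $F$ and $G=1$. \qed

\section{Proof of Theorem~\ref{thm:height}}\label{sec:height}

A \emph{refinement} of $\vv X=(X,W)$ is a variable of the form $(X,(W,W_1))$. Passing to refinements cannot increase the entropy $\cH$ of any sum. For $a\ne0$ write $S_a\vv U:=\vv U+a\vv U$, the two copies being independent as always. Thus
\[
\cH(S_a\vv U)=\cH(\vv U)+\ell_{\vv U}(a).
\]
The operations $S_a$ commute, and $S_{a_1}\cdots S_{a_n}\vv U$ is a sum of $2^n$ independent copies of $\vv U$ whose coefficients are the subproducts of $a_1,\dots,a_n$. We need the following inequality of Pl\"unnecke type.

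\begin{proposition}\label{prop:plun}
Let $a_1,\dots,a_n$ be non--zero reals, not necessarily distinct, and let $\Delta:=\sum_i\ell_{\vv X}(a_i)$. Then $\vv X$ has a refinement $\vv Y$ with
\[
\cH(\vv Y)\ge\cH(\vv X)-2\Delta\qquad\text{and}\qquad\cH(S_{a_1}\cdots S_{a_n}\vv Y)\le\cH(\vv Y)+4e^8\Delta .
\]
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm:height} from Proposition~\ref{prop:plun}]
By Lemma~\ref{lem:basic} we may assume that $F$ is non--zero and has non--negative coefficients. Then $F(\lambda)$ is a sum of $p:=\|F\|$ monomials in $\lambda$, with repetitions. Let $r=\lceil\log_2(p^2+1)\rceil$. Apply Proposition~\ref{prop:plun} to the list in which each $\lambda_e$ occurs $d_e$ times and $1$ occurs $r$ times, so that
\[
\Delta=\sum_ed_e\,\ell_{\vv X}(\lambda_e)+r\,\ell_{\vv X}(1).
\]
Put $\vv V:=S_{\lambda_1}^{d_1}\cdots S_{\lambda_N}^{d_N}\vv Y$, and let $\vv V_m$ be the sum of $m$ independent copies of $\vv V$. Then $\vv V_{2^r}=S_1^r\vv V$. With $A:=4e^8\Delta$, we have
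\[
\cH(\vv Y)\le\cH(\vv V_m)\le\cH(\vv Y)+A\qquad(1\le m\le p^2+1).
\]
By \eqref{submod}, the increments $\cH(\vv V_{m+1})-\cH(\vv V_m)=D(\vv V,\vv V_m)$ are non--increasing. Hence $D(\vv V,\vv V_p)\le A/p$.

If $\mu$ is one of the $p$ monomials, then $\mu\vv Y$ is a summand of $\vv V$, and so $D(\mu\vv Y,\vv V_p)\le A/p$. By \eqref{split}, $D(F(\lambda)\vv Y,\vv V_{p^2})\le A$. As $\vv Y$ is a summand of $\vv V_{p^2}$, it follows that
\[
\cH(\vv Y+F(\lambda)\vv Y)\le\cH(\vv V_{p^2}+F(\lambda)\vv Y)\le\cH(\vv Y)+2A\le\cH(\vv X)+2A .
\]
Finally we remove the extra side information. In each of the two copies it carries information $T(\cH(\vv X)-\cH(\vv Y))\le2T\Delta$ about that copy. By data processing, removing it increases the left--hand side by at most $4\Delta$. Therefore $\ell_{\vv X}(F(\lambda))\le2A+4\Delta$.
\end{proof}

\section{Proof of Proposition~\ref{prop:plun}}\label{sec:plun}

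We follow the idea of Petridis \cite{Petridis} of passing to a subset with minimal growth, with refinements in place of subsets. The role of submodularity is played by the next lemma. It is a form of the fibring inequality of Gowers, Green, Manners and Tao \cite{GGMT}.

\begin{lemma}\label{lem:fibre}
Let $\vv U,\vv V$ be variables. Let $\vv V^*$ be the refinement of $\vv V$ obtained by revealing $U+V$ and the side information of $\vv U$. Then, for all $a\neq0$,
\begin{align*}
\cH(\vv U+\vv V)+\cH(\vv V^*)&=\cH(\vv U)+\cH(\vv V),\\
\ell_{\vv U+\vv V}(a)+\ell_{\vv V^*}(a)&\le\ell_{\vv U}(a)+\ell_{\vv V}(a).
\end{align*}
\end{lemma}

\begin{proof}
Condition throughout on the original side information. The identity is the chain rule for the pair $(U+V,V)$, and it shows that $\cH(\vv V^*)$ is finite. Let $U',V'$ be independent copies of $U,V$, and put $\Sigma=U+V+a(U'+V')$. Then
\begin{align*}
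\ent(U+aU')+\ent(V+aV')&=\ent(\Sigma)+\ent(V+aV'\,|\,\Sigma)\\
&\ge\ent(\Sigma)+\ent(V+aV'\,|\,U+V,\,U'+V').
\end{align*}
Divide by $T$ and subtract the identity.
\end{proof}

A single minimisation controls only the sum of the quantities $\ell(a_i)$, and so allows us to apply only some of the operations $S_{a_i}$. We therefore work in stages. For $E\subset\{1,\dots,n\}$ let $S^E$ be the product of the $S_{a_i}$ with $i\notin E$, so that $E$ is the set of indices not yet used. Put
\[
y(\vv U):=\cH(\vv U)-\cH(\vv X)+4\Delta .
\]
We construct successive refinements $\vv X_k$ of $\vv X$ and decreasing sets $E_k$ such that
\begin{align}
\sum_{i\in E_k}\ell_{\vv X_k}(a_i)&\le4^{-k}\Delta,\label{Pa}\\
\cH(\vv X_k)&\ge\cH(\vv X)-(2-2^{1-k})\Delta,\label{Pb}\\
y(S^{E_k}\vv X_k)&\le4\Delta\exp(8-2^{3-k}).\label{Pc}
\end{align}
This suffices. By Lemma~\ref{lem:basic}(iii), each term in \eqref{Pa} is bounded below by a positive number independent of $k$. So $E_k$ is empty for some $k$, and $\vv Y=\vv X_k$ has the required properties by \eqref{Pb} and \eqref{Pc}.

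For $k=0$ take $\vv X_0=\vv X$ and $E_0=\{1,\dots,n\}$. Suppose that $\vv X_k$ and $E_k$ have been constructed. Let $\kappa=2^{-k}$ and
\[
\Phi(\vv U):=\sum_{i\in E_k}\ell_{\vv U}(a_i)-\kappa\,\cH(\vv U).
\]

\noindent\emph{Choice of $\vv X_{k+1}$.} On refinements of $\vv X_k$ we have $\Phi\ge-\kappa\cH(\vv X_k)$. Choose a refinement $\vv X_{k+1}$ for which $\Phi(\vv X_{k+1})$ is at most $\Phi(\vv X_k)$ and is within $2^{-n}\kappa\Delta$ of the infimum. Put $w_i:=\ell_{\vv X_{k+1}}(a_i)>0$. By \eqref{Pa},
\[
\sum_{i\in E_k}w_i+\kappa\big(\cH(\vv X_k)-\cH(\vv X_{k+1})\big)\le\kappa^2\Delta .
\]
Both terms on the left are non--negative. This gives \eqref{Pb} for $k+1$, and also $\sum_{i\in E_k}w_i\le\kappa^2\Delta$.

\medskip

\noindent\emph{Sums of copies of $\vv X_{k+1}$.} Let $\vv U$ be any variable and let $\vv V=b\vv X_{k+1}$ with $b\ne0$. Lemma~\ref{lem:fibre} gives
\[
\Phi(\vv U+\vv V)\le\Phi(\vv U)+\Phi(\vv V)-\Phi(\vv V^*).
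\]
Dilation by $b$ changes $\Phi$ by the constant $-\kappa\log|b|$, and $b^{-1}\vv V^*$ is a refinement of $\vv X_k$. By near--minimality, $\Phi(\vv V)-\Phi(\vv V^*)\le2^{-n}\kappa\Delta$.

Now let $\vv U=S^E\vv X_{k+1}$ for any $E$. Starting from the summand with coefficient $1$ and adding the fewer than $2^n$ others one at a time, we get $\Phi(\vv U)\le\Phi(\vv X_k)+\kappa\Delta$. By \eqref{Pa} and \eqref{Pb},
\begin{equation}\label{key}
\sum_{i\in E_k}\ell_{\vv U}(a_i)\le\kappa\big(\cH(\vv U)-\cH(\vv X_k)+2\Delta\big)\le\kappa\,y(\vv U).
\end{equation}

\noindent\emph{Choice of $E_{k+1}$.} Start with $E=E_k$, and note that $y(S^{E_k}\vv X_{k+1})\le y(S^{E_k}\vv X_k)$. Suppose that $\sum_{i\in E}w_i>\kappa^2\Delta/4$, and let $\vv U=S^E\vv X_{k+1}$. By \eqref{key} some $i\in E$ satisfies
\[
\ell_{\vv U}(a_i)\le\frac{w_i}{\sum_{j\in E}w_j}\,\kappa\,y(\vv U)\le\frac{4w_i}{\kappa\Delta}\,y(\vv U).
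\]
Remove this $i$ from $E$. This replaces $\vv U$ by $S_{a_i}\vv U$, and so multiplies $y(\vv U)$ by at most $\exp(4w_i/(\kappa\Delta))$. Continue until $\sum_{i\in E}w_i\le\kappa^2\Delta/4$, and let $E_{k+1}$ be the final set. Then \eqref{Pa} holds for $k+1$. The removed weights sum to at most $\kappa^2\Delta$, so $y$ has been multiplied by at most $e^{4\kappa}$. This gives \eqref{Pc} for $k+1$ and completes the proof. \qed

\end{document}
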